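\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}

\begin{document}
\title[Sharp Lower Deviations and Law of Iterated Logarithm in Directed Polymers]{Sharp Lower Deviations and Law of Iterated Logarithm in Directed Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z_n$ be the partition function of the log-gamma polymer from $(0,0)$ to $(n,n)$. We show that $\log Z_n$ falls $a$ Tracy--Widom units below its first order value with probability $\exp(-(1+o(1))a^3/12)$, throughout the range $1\ll a\ll n^{2/3}$. The point-to-line free energy obeys the same estimate with $1/6$ in place of $1/12$. We deduce the $\liminf$ law of iterated logarithm for $\log Z_n$, with its exact constant. The results hold for every planar polymer or last passage model with i.i.d.\ weights that converges to the directed landscape and satisfies some non-sharp tail bounds. No rate of convergence and no formula at finite $n$ is used. The proof stacks line-to-point events in independent slabs, and obtains the sharp cost of one such event by a change of measure.
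\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}
The free energy of a planar directed polymer of length $n$ is expected to fluctuate on the scale $n^{1/3}$, with a Tracy--Widom limit whose left tail is $\exp(-(1+o(1))a^3/12)$. A limit theorem concerns fixed $a$. Many applications, such as the law of iterated logarithm, need $a$ to grow with $n$. For some zero temperature models this regime has been reached through random matrices or Riemann--Hilbert problems. For the log-gamma polymer, the basic solvable lattice model at positive temperature, we know of no earlier bounds that match even up to a constant in the exponent. In this paper we show that the sharp tail follows from the scaling limit itself.

\begin{definition}
Let $\omega_v$ be i.i.d.\ real weights on the lattice $\{(x,t)\in\Z^2: x+t \text{ even}\}$, and let $\beta\in(0,\infty]$. A path takes steps $(\pm1,1)$. Its weight $\omega(\pi)$ is the sum of the weights of its vertices, the first one excluded. The free energy of a set of paths is $\beta^{-1}\log\sum_\pi e^{\beta\omega(\pi)}$, or $\max_\pi\omega(\pi)$ if $\beta=\infty$. We write $X(p;q)$ for the free energy of all paths from $p$ to $q$, and, for even $n$,
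$$X_n=X(0,0;0,n),\qquad X_n^*=\max_y X(0,0;y,n).$$
\end{definition}

A real point $(x,t)$ stands for the lattice point at time $\lfloor t\rfloor$ with the largest position not exceeding $x$. With this convention $X(p;r)\ge X(p;q)+X(q;r)$, and free energies over time intervals with disjoint interiors are independent.

Let $\cL$ be the directed landscape \cite{DOV}; the facts we need about it are listed in Section \ref{s:dl}. We assume that the weights have been centred and scaled, by replacing $(\omega,\beta)$ with $((\omega-\mu)/\nu,\beta\nu)$ for suitable constants $\mu$ and $\nu>0$, so that the following hold.

\begin{itemize}
\item[(A1)] For some $\chi>0$, the functions
$$L^\ell(x,s;y,t):=\ell^{-1/3}X(\chi\ell^{2/3}x,\ell s;\chi\ell^{2/3}y,\ell t)$$
converge in law to $\cL$ as $\ell\to\infty$, uniformly on compact subsets of $\{s<t\}$.
\item[(A2)] There are $c,C>0$ such that for all $r\ge0$ and all lattice points with $t\geq 1$ and $|x|\le t/2$,
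\begin{align}
\P\big(X(0,0;x,t)\ge -cx^2/t+rt^{1/3}\big)&\le Ce^{-cr},\label{e:up}\\
\P\big(X(0,0;x,t)\le -Cx^2/t-rt^{1/3}\big)&\le Ce^{-c\min(r^{3/2},\,rt^{1/3})}.\label{e:low}
\end{align}
\item[(A3)] $\P(\omega\le -r)\le Ce^{-cr^3}$ for all $r\ge 0$.
\end{itemize}

Our first result identifies the deepest valleys of the coupled sequence $\{X_n\}$.

\begin{maintheorem}\label{t:lil}
Under {\rm(A1)--(A3)}, almost surely,
$$\liminf_{n\to\infty}\frac{X_n}{n^{1/3}(\log\log n)^{1/3}}=-12^{1/3}.$$
\end{maintheorem}

It rests on the second result, which occupies most of the paper.

\begin{maintheorem}\label{t:tail}
Assume {\rm(A1)--(A3)}. For every $\eps>0$ there are $a_0,\eps_0>0$ such that, for all even $n$ and $a_0\le a\le\eps_0n^{2/3}$,
\begin{align}
e^{-(\frac1{12}+\eps)a^3}&\le\P(X_n\le-an^{1/3})\le e^{-(\frac1{12}-\eps)a^3},\label{e:p2p}\\
e^{-(\frac1{6}+\eps)a^3}&\le\P(X^*_n\le-an^{1/3})\le e^{-(\frac1{6}-\eps)a^3}.\label{e:p2l}
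\end{align}
The lower bound in \eqref{e:p2p} also holds with $\max_{|x|\le n^{2/3}}X(x,0;0,n)$ in place of $X_n$.
\end{maintheorem}

In the log-gamma polymer \cite{Sep}, $\beta=1$ and $e^{-\omega}$ has the Gamma distribution with shape $\theta>0$. In the usual coordinates, let $Z_n$ be the partition function of up/right paths from $(0,0)$ to $(n,n)$, without the weight at the origin. Let $Z_n^*$ be that of all up/right paths of $2n$ steps from the origin. Write $\Psi$ for the digamma function.

\begin{corollary}\label{c:lg}
Fix $\theta>0$ and put $\sigma=|\Psi''(\theta/2)|^{1/3}$. If $a\to\infty$ and $a=o(n^{2/3})$, then
$$\log\P\big(\log Z_n\le-2n\Psi(\theta/2)-a\sigma n^{1/3}\big)\sim-\frac{a^3}{12}.$$
The same holds for $Z_n^*$ with $-a^3/6$ on the right. Moreover, almost surely,
$$\liminf_{n\to\infty}\frac{\log Z_n+2n\Psi(\theta/2)}{n^{1/3}(\log\log n)^{1/3}}=-12^{1/3}\sigma .$$
\end{corollary}

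\subsection{Background and related results}\label{s:bg}
Ledoux \cite{Led} raised the question of the $\liminf$ law of iterated logarithm for exponential last passage percolation. Basu, Ganguly, Hegde and Krishnapur \cite{BGHK} established its order. They forced a passage time to be small by making line-to-point passage times small in independent slabs, and they bounded the probability of a small line-to-point time from below by a change of measure in a tridiagonal matrix model. Baslingker, Basu, Bhattacharjee and Krishnapur \cite{BBBK} later found the sharp tails of Laguerre ensembles and the constant in Ledoux's conjecture.

We take the two devices of \cite{BGHK} as our starting point. There the slabs are dyadic and there are $\log n$ of them. Here we use of order $a^{3/2}$ slabs inside a single system, and each one carries many line-to-point events, with varying slope and depth. There is no matrix model, so the change of measure is carried out in the directed landscape.

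\medskip\noindent\textbf{Lower tail estimates.}
Sharp moderate deviations were obtained by Riemann--Hilbert methods for Poissonian \cite{LMR} and geometric \cite{BDMMZ} last passage percolation. Ganguly and Hegde \cite{GH} obtained the exponent $3$, without the constant, in general last passage models under hypotheses similar to (A2). At positive temperature, the lower tail and the law of iterated logarithm are known for the KPZ equation \cite{CG,DG}. For the O'Connell--Yor polymer, Landon and Sosoe \cite{LS} proved cubic bounds up to logarithmic factors. For the log-gamma polymer, Tracy--Widom convergence is proved in \cite{BCR,BCD}. The best moderate deviation bounds we know of are those of Basu, Sepp\"al\"ainen and Shen \cite{BSS}, which place the probability in \eqref{e:p2p} between $e^{-Ca^3\log a}$ and $e^{-ca^{3/2}}$, the former in a slightly smaller range of $a$. Cubic tails of the limiting KPZ fixed point have recently been derived from the KP equation by Quastel and Rodriguez \cite{QR}; our concern is the finite system.

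\medskip\noindent\textbf{Other borrowed ideas.}
Bounding a lower tail by averaging over many separated paths goes back to Kesten \cite{Kes}, and is used on the KPZ scale in \cite{GH,LS}. Proposition \ref{p:cubic} is an adaptation of that argument. The stepping back in Lemma \ref{l:max} comes from \cite{BSidS}. The view that a lower deviation has a local cost per unit area is that of Olla and Tsai \cite{OT}, and the power $5/2$ in our cost appears in the work of Derrida and Lebowitz \cite{DL}. The parabolic ansatz of Section \ref{s:lens} is modelled on the inviscid solutions of weak noise theory \cite{KMS}.

\subsection{Organization of the article}
Section \ref{s:lil} derives Theorem \ref{t:lil} and Corollary \ref{c:lg} from Theorem \ref{t:tail}, and Section \ref{s:tail} proves Theorem \ref{t:tail}. Constants $c,C>0$ depend only on the model, unless indicated, and may change from line to line.

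\section{The Law of Iterated Logarithm: Proof of Theorem \ref{t:lil}}\label{s:lil}
By (A3), the weight of a single path of $t$ steps is below $-Ct-u$ with probability at most $e^{-u}$. Hence, after increasing $C$, \eqref{e:low} holds for all $|x|\le t$. We begin with a maximal inequality that will be used throughout.

\begin{lemma}\label{l:max}
Let $n\geq1$, $r\ge0$, and let $I$ be an interval of length $n^{2/3}$. With probability at least $1-Ce^{-cr}$,
$$\max\{X(x,0;y,t),\,X(x,t;y,n)\}\le rn^{1/3}-c(x-y)^2/n$$
for all $0\le t\le n$ and all $x,y$ of which at least one lies in $I$.
\end{lemma}

\begin{proof}
Let $I_j=I+jn^{2/3}$, and let $M$ be the maximum of $X(x,0;y,t)$ over $x\in I_j$, $y\in I_k$ and $0\le t\le n$. We may assume $|j-k|n^{2/3}\le 2n$, since otherwise there are no paths. Let $p$ be the left end of $I_j$ at time $-4n$, and $q$ the left end of $I_k$ at time $5n$.

On $\{M\ge u\}$, take the first $t$ at which a value at least $u$ occurs, and choose the corresponding $x,y$ by a fixed rule. This choice involves only weights at times in $(0,t]$. Given the choice, $X(p;x,0)$ and $X(y,t;q)$ are independent, and by \eqref{e:low} each exceeds $-Cn^{1/3}$ with probability at least $1/2$. Thus $\P(M\ge u)\le4\P(X(p;q)\ge u-2Cn^{1/3})$, and \eqref{e:up} gives
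$$\P\big(M\ge(r-c(j-k)^2)n^{1/3}\big)\le Ce^{-cr}.$$
Replace $r$ by $r+c(j-k)^2/2$ and sum over the pairs with $j=0$ or $k=0$. For $X(x,t;y,n)$, use the last time $t$ instead of the first.
\end{proof}

The next estimate has the right exponent but not the right constant. It is proved in Section \ref{s:cubic}.

\begin{proposition}\label{p:cubic}
For all lattice points $(x,n)$ with $n\ge1$ and $|x|\le n/2$, and all $m>0$,
\begin{equation}\label{e:lap}
\log\E e^{-mX(0,0;x,n)}\le Cm\big(\sqrt{mn}+x^2/n+n^{1/3}\big).
\end{equation}
Consequently $\P(X(0,0;x,n)\le-rn^{1/3})\le e^{-cr^3}$ for all $r\ge C(1+x^2n^{-4/3})$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:lil}]
Put $a_n=(12\log\log n)^{1/3}$ and fix $\eps\in(0,1)$.

We first bound the $\liminf$ from below. Let $N$ be a power of two. For even $n\le N$, the interval $[0,n]$ is a union of dyadic intervals of even length, at most one of each length $2^{-j}N$. By Proposition \ref{p:cubic}, the free energy between the two points with position $0$ at the ends of such an interval is below $-r2^{-j/6}N^{1/3}$ with probability at most $\exp(-cr^32^{j/2})$. Summing over the $2^j$ intervals and over $j$ gives, for large $r$,
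\begin{equation}\label{e:min}
\P\Big(\min_{n\le N}X_n\le-CrN^{1/3}\Big)\le e^{-cr^3}.
\end{equation}
Let $n_k=2\lfloor(1+\eta)^k\rfloor$. By \eqref{e:p2p} and the Borel--Cantelli lemma, eventually $X_{n_k}\ge-(1+\eps)a_{n_k}n_k^{1/3}$. By \eqref{e:min},
$$\P\Big(\min_{n_k\le n\le n_{k+1}}X(0,n_k;0,n)\le-\eps a_{n_k}n_k^{1/3}\Big)\le\exp(-c\eps^3a_{n_k}^3/\eta),$$
which is summable if $\eta$ is small. Superadditivity now shows that $X_n\ge-(1+2\eps)a_nn^{1/3}$ for all large $n$.

For the other direction let $n_k=k!$ and $N_k=n_k-n_{k-1}$, for $k\ge3$. The events
$$A_k=\Big\{X(x,n_{k-1};0,n_k)\le-(1-\eps)a_{n_k}N_k^{1/3}\ \text{ for all }|x|\le N_k^{2/3}\Big\}$$
are independent. By the last assertion of Theorem \ref{t:tail}, $\P(A_k)\ge(\log n_k)^{-(1-\eps)}$ for large $k$. So infinitely many $A_k$ occur. By Lemma \ref{l:max} and the Borel--Cantelli lemma, for all large $k$ and all $x$,
$$X(0,0;x,n_{k-1})\le k^{1/6}n_{k-1}^{1/3}-cx^2/n_{k-1},\qquad X(x,n_{k-1};0,n_k)\le k^{1/6}n_k^{1/3}.$$
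If $|x|>N_k^{2/3}$, the sum of these two free energies is at most $-ckn_k^{1/3}$. If $|x|\le N_k^{2/3}$ and $A_k$ occurs, it is at most $-(1-\eps-o(1))a_{n_k}n_k^{1/3}$. Finally, $X_{n_k}$ exceeds the maximum of this sum over $x$ by at most $\beta^{-1}\log(2n_k+1)$. Letting $\eps\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lg}]
We check the assumptions with $\mu=-\Psi(\theta/2)$ and $\nu=2^{-1/3}\sigma$. The lower tail of $\omega$ is doubly exponential, which gives (A3).

Zhang \cite{Zha} proved that the log-gamma free energy, centred in proportion to the number of steps and rescaled, converges in law to $\cL$ uniformly on compact sets. This is (A1). The endpoints in \cite{Zha} are displaced along a coordinate axis rather than an antidiagonal. That changes rescaled times by $O(\ell^{-1/3})$ and does not affect the limit. The value of $\nu$ is fixed by the one-point theorem \cite{BCR,BCD}.

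Before centring, the limit shape is \cite{Sep}
$$f(x,t)=\inf_{0<\rho<\theta}\Big\{-\tfrac{t+x}2\Psi(\rho)-\tfrac{t-x}2\Psi(\theta-\rho)\Big\}.$$
It is homogeneous, concave and even in $x$, and smooth near $x=0$ with $\partial_x^2f(0,1)<0$. Hence $cx^2/t\le\mu t-f(x,t)\le Cx^2/t$ for $|x|\le t/2$. By \cite[Section 3]{BSS}, uniformly over such directions, the free energy differs from $f(x,t)$ by more than $rt^{1/3}$ with probability at most $C\exp(-c\min(r^{3/2},rt^{1/3}))$. This gives (A2). Now apply Theorems \ref{t:lil} and \ref{t:tail} at length $2n$, noting that summing over the endpoint instead of maximizing changes the free energy by $O(\log n)$.
\end{proof}

\subsection{Sharpness and possible extensions}
The range $a=o(n^{2/3})$ is the natural one: for weights bounded below, the probability in \eqref{e:p2p} vanishes once $a\ge Cn^{2/3}$. Some condition like (A3) is also needed. If $-\omega$ has a tail $e^{-r^p}$ with $p<2$, a single low weight at the endpoint costs less than $a^3$ when $a$ is close to $n^{2/3}$. We have not tried to find the optimal $p$.

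Exponential last passage percolation satisfies the assumptions by \cite{DV,LR}. There Theorem \ref{t:lil} recovers the constant $-192^{1/3}$ of \cite{BBBK}. For general weights, (A1) and (A2) remain hypotheses. What the theorems show is that no further input is needed once these are established.

\section{Lower Deviations: Proof of Theorem \ref{t:tail}}\label{s:tail}
We start with an overview. Put $T=a^{3/2}$ and $\ell=n/T$. The event in \eqref{e:p2p} is $\{L^\ell(0,0;0,T)\le-T\}$, and the moderate deviation regime is the one where $T$ and $\ell$ both tend to infinity, at unrelated speeds. We cut space-time into cells of large but fixed size in these units. In one cell, (A1) applies without any rate. There are of order $T^2=a^3$ relevant cells, so an error of $o(1)$ per cell is harmless.

For the upper bound, we compare the free energy with its average along a family of ordered paths. This leads to the Laplace transform of a bundle of parallel segments, which is governed by a constant $\kappa$. For the lower bound, we impose in each cell that all line-to-point free energies be low. The main step, Proposition \ref{p:seed}, shows that this much stronger event costs no more than the Laplace transform predicts. The two bounds therefore agree, and their common constant can be read off from the Tracy--Widom law.

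\subsection{Decoupling and the cubic bound}\label{s:cubic}
Put $b=\beta^{-1}\log2$. Free energies are increasing in the weights, so Harris' inequality applies to them.

\begin{lemma}\label{l:dec}
There are $r_0,c_1>0$ such that the following hold for all $n\ge1$.

{\rm(a)} Let $J$ be an interval and $r\ge r_0$. With probability at least $1/2$, for all $x\in J$ and all $y$, the paths from $(x,0)$ to $(y,n)$ that leave the $rn^{2/3}$-neighbourhood of $J$ have free energy at most $-c_1r^2n^{1/3}$.

{\rm(b)} Let $J_i$ be finitely many intervals whose $r_in^{2/3}$-neighbourhoods are disjoint, where $r_i\ge r_0$. Let $Y_i$ be the array $\big(X(x,0;y,n)\vee(-c_1r_i^2n^{1/3})\big)_{x,y\in J_i}$. For nonnegative decreasing functions $F_i$,
$$\E\prod_iF_i(Y_i)\le\prod_i2\,\E F_i(Y_i-b).$$
If $r_i>n^{1/3}$, the truncation in $Y_i$ may be omitted.
\end{lemma}

\begin{proof}
(a) There are at most $2n$ possible first exit points $(w,s)$, with only two values of $w$. By Lemma \ref{l:max}, with probability at least $1/2$, we have $X(x,0;w,s)\le(C-cr^2)n^{1/3}$ and $X(w,s;y,n)\le Cn^{1/3}$ for all of them, all $x\in J$ and all $y$. Add these and $\beta^{-1}\log(2n)$.

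(b) Define $Y_i'$ like $Y_i$, using only paths that stay in the neighbourhood of $J_i$. The $Y_i'$ are independent and $Y_i'\le Y_i$, so the left side is at most $\prod_i\E F_i(Y_i')$. On the decreasing event $G_i$ of part (a) we have $Y_i\le Y_i'+b$. By Harris' inequality, $\frac12\E F_i(Y_i')\le\E[F_i(Y_i')\one_{G_i}]\le\E F_i(Y_i-b)$. If $r_i>n^{1/3}$, no path leaves the neighbourhood.
\end{proof}

Call pairs of lattice points $(x_j,0),(y_j,n)$, $1\le j\le N$, a \emph{$K$-regular family} if each pair is joined by a path and
$$|x_j-y_j|\le Kn^{2/3},\qquad |x_i-x_j|\ge(|i-j|/K-K)n^{2/3}.$$
Their \emph{deficits} are $D_j=n^{-1/3}\max(-X(x_j,0;y_j,n),0)$.

\begin{lemma}\label{l:vit}
Put $s(r)=\sqrt r\wedge n^{1/3}$. Suppose that a $K$-regular family satisfies $\P(D_j\ge r)\le e^{-\lambda rs(r)}$ for all $j$ and all $r\ge r_1$. There are $c_K>0$, depending on $K$, and $r_2$, depending on $K,\lambda,r_1$, such that
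$$\E\exp\Big(c_K\lambda\sum_jD_j\one_{\{D_j\ge r_2\}}\Big)\le e^N.$$
\end{lemma}

\begin{proof}
Take $r_2$ to be a large integer and let $d_j=\lfloor D_j\rfloor$. Among the indices with $d_j\ge r_2$, select one with the largest $d_j$, discard all others within distance $C_Ks(d_j)$ of it, and repeat. Then
$$\sum_jD_j\one_{\{D_j\ge r_2\}}\le C_K'\sum_{j\text{ selected}}d_js(d_j).$$
Fix a possible selected set and the values $d_j$ on it. If $C_K$ is large, Lemma \ref{l:dec}(b) applies to the selected pairs, with radii equal to a large constant times $s(d_j)$, and the truncation does not affect the events $\{D_j\ge d_j\}$. So this outcome has probability at most
$$\prod2\P(D_j\ge d_j-b)\le\prod2e^{-\lambda d_js(d_j)/4}.$$
With $c_K=1/(8C_K')$, the sum over all outcomes is at most $(1+2\sum_{d\ge r_2}e^{-\lambda d/8})^N\le e^N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cubic}]
It suffices to prove that, for a small constant $c$,
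\begin{equation}\label{e:lap2}
\log\E e^{-cmX(0,0;x,n)}\le Cm^{3/2}n^{1/2}\qquad\text{for }m\ge\max(n^{-1/3},x^4/n^3).
\end{equation}
Indeed, smaller $m$ then follow from Jensen's inequality, which gives \eqref{e:lap}. The tail bound is Markov's inequality with $m$ a small multiple of $r^2n^{-1/3}$.

Put $\bar t=\min(t,n-t)$ and $w(t)=\frac12\min(\bar t,m^{1/4}\bar t^{\,3/4})$. For $z\in[0,1]$, the curve $\gamma_z(t)=xt/n+zw(t)$ is $1$-Lipschitz, so its rounding is a lattice path from $(0,0)$ to $(x,n)$. Cut $[0,n]$ at integer times into slabs. Then $X(0,0;x,n)$ is at least the sum over slabs $[t,t']$ of the independent variables
$$V=\int_0^1X(\gamma_z(t),t;\gamma_z(t'),t')\,dz.$$
Let $t_0=\max(m,m^{-3})$. Call the times with $\bar t\le t_0$ the end zones; if $n\le4t_0$, treat all of $[0,n]$ as one end zone.

\emph{End zones, $m\ge1$.} Use slabs of length one. Then $V=\sum_vp_v\omega_v$, where $\sum_v p_v=1$ and $p_v\le C/(1+\bar t)$. By (A3), $\log\E e^{-\rho\omega}\le C(\rho+\rho^{3/2})$ for all $\rho\ge0$. As $\bar t\le2m$, we get $\log\E e^{-cmV}\le Cm^{3/2}(1+\bar t)^{-1/2}$.

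\emph{End zones, $m<1$.} Use a single slab for each zone. Its length is $h\asymp m^{-3}$, and the curves move by $O(h^{2/3})$ across it. By \eqref{e:low} and Jensen's inequality, $\log\E e^{-cmV}\le C\le Cm^{3/2}n^{1/2}$.

\emph{Remaining times.} Use slabs of length $h\asymp(\bar t/m)^{3/4}$, on each of which $\bar t$ varies by a bounded factor. This is possible because $1\le(\bar t/m)^{3/4}\le\bar t$. Since $|x|/n\le(m/n)^{1/4}$, the curves move by $O(h^{2/3})$ across a slab. Also $w\asymp mh$, and $mh^{1/3}$ is bounded below. Take an integer $N\asymp mh^{1/3}$. For each $z_0\in[0,1/N]$, the parameters $z_0+j/N$, $0\le j<N$, give a $K$-regular family with $K$ an absolute constant. By \eqref{e:low}, Lemma \ref{l:vit} applies with some fixed $\lambda>0$. Averaging over $z_0$ by Jensen's inequality,
$$\log\E e^{-cmV}\le CN\le Ch\,m^{3/2}\bar t^{\,-1/2}.$$

Summing over the slabs proves \eqref{e:lap2}.
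\end{proof}

The cubic bound lets us apply Lemma \ref{l:vit} again, now with $\lambda$ as large as we please. Thus for every $K$ and $q$ there is $D_0$ such that, for all large $n$ and every $K$-regular family,
\begin{equation}\label{e:ui}
\E\exp\Big(q\sum_jD_j\one_{\{D_j\ge D_0\}}\Big)\le e^N.
\end{equation}

\subsection{The directed landscape and the constant $\kappa$}\label{s:dl}
We use the following facts from \cite{DOV}. The landscape is continuous and superadditive. It is independent over disjoint time intervals and invariant in law under translations. For $q>0$ and $v\in\R$, both
\begin{equation}\label{e:sym}
q^{-1}\cL(q^2x,q^3s;q^2y,q^3t)\quad\text{and}\quad\cL(x+vs,s;y+vt,t)+2v(y-x)+v^2(t-s)
\end{equation}
have the law of $\cL$, as processes. For $x\le x'$ and $y\le y'$,
\begin{equation}\label{e:quad}
\cL(x,s;y,t)+\cL(x',s;y',t)\ge\cL(x,s;y',t)+\cL(x',s;y,t).
\end{equation}
There is a finite random $\mathsf C$ such that, for all $\mathbf u=(x,s;y,t)$,
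\begin{equation}\label{e:shape}
\Big|\cL(\mathbf u)+\frac{(y-x)^2}{t-s}\Big|\le\mathsf C\,(t-s)^{1/3}\log^{4/3}\Big(\frac{2(\|\mathbf u\|+2)}{t-s}\Big)\log^{2/3}(\|\mathbf u\|+2).
\end{equation}
The variables $\cL(0,0;0,1)$ and $2^{2/3}\sup_x\cL(x,0;0,1)$ have the GUE and GOE Tracy--Widom laws $F_2$ and $F_1$ \cite{DOV,Joh}. As $a\to\infty$, $\log F_2(-a)\sim-a^3/12$ and $\log F_1(-a)\sim-a^3/24$ \cite{BBD}.

By (A1), Harris' inequality and Lemma \ref{l:dec}(b) pass to $\cL$, with $b=0$, for bounded continuous functionals of its restriction to a compact set. By monotone limits, Harris' inequality extends to events that prescribe upper bounds for $\cL$ on an arbitrary set of arguments.

Write $\cL_T(p;q)=T^{-1}\cL(Tp;Tq)$.

\begin{lemma}\label{l:crude}
{\rm(a)} For $\eps>0$, $\delta\le c\eps$ and $T\ge1/\delta$,
$$\P\Big(\min_{|x|,|y|\le\delta}\cL_T(x,0;y,\delta)\le-\eps\Big)\le e^{-cT^2\eps^3/\delta}.$$
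{\rm(b)} For each $\varphi>0$ there is $C_\varphi$ such that, for all $t\in[1/2,1]$ and all large $T$,
$$\P\big(\cL_T(x,0;y,t)\le-\varphi\text{ for all }x\in\R,\ y\in[0,1]\big)\ge e^{-C_\varphi T^2}.$$
\end{lemma}

\begin{proof}
(a) Since $\cL_T(\delta p;\delta q)=\delta\cL_{\delta T}(p;q)$, we may take $\delta=1$ and $\eps$ large. Join $(0,1/2)$ to $(y,1)$ through the points $(y_k,1-2^{-k})$, where $y_1=0$ and, for $k\geq2$, $y_k\in2^{-k}\Z$ is nearest to $y$. As $y$ varies there are at most $C2^k$ possible $k$th steps. By \eqref{e:sym} and the tail of $F_2$, each has value below $-c\eps2^{-k/6}$ with probability at most $C\exp(-c'T^2\eps^32^{k/2})$. Also $\cL_T(y_k,1-2^{-k};y,1)\to0$ by \eqref{e:shape}. Take a union bound, and treat the time interval $[0,1/2]$ in the same way.

(b) By the tail of $F_1$, the event $\{\sup_x\cL_T(x,0;0,t+\delta)\le-\varphi-1\}$ has probability at least $e^{-CT^2}$, where $C$ depends on $\varphi$ but not on $\delta\le1$. Choose $\delta$ so small that, by (a), at least half of this probability remains when we also require $\cL_T(y,t;0,t+\delta)\ge-1$ for all $|y|\le\delta$. Superadditivity gives the desired event for $|y|\le\delta$. Cover $[0,1]$ by translates and use Harris' inequality.
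\end{proof}

Define
$$g(W,\tau)=\log\E\exp\Big(-\int_0^W\cL(x,0;x,\tau)\,dx\Big),\qquad\zeta(\tau)=\sup_{W>0}\frac{g(W,\tau)}W.$$
By \eqref{e:ui} and the inequalities of Jensen and Fatou, $g(W,\tau)\le C(W+1)$ locally uniformly in $\tau>0$. By Harris' inequality, $g$ is superadditive in $W$. So $\zeta$ is locally bounded above, and the supremum is approached along arbitrarily large $W$. By superadditivity of $\cL$ and independence, $g$ and $\zeta$ are subadditive in $\tau$. Therefore
\begin{equation}\label{e:kappa}
\kappa:=\lim_{\tau\to\infty}\frac{\zeta(\tau)}\tau=\inf_{\tau>0}\frac{\zeta(\tau)}\tau<\infty.
\end{equation}
The scaling in \eqref{e:sym}, with $q=\rho^{1/3}$, gives
\begin{equation}\label{e:rho}
\log\E\exp\Big(-\rho\int_0^W\cL(x,0;x,\tau)\,dx\Big)\le W\rho^{2/3}\zeta(\rho\tau).
\end{equation}
Take $W=\tau$ large and $\rho=C_1+1$, with $C_1$ the constant of Lemma \ref{l:crude}(b) for $\varphi=1$. The left side is then at least $\tau^2$, so $\kappa>0$. The cost per unit area of a slowdown $\varphi$ will be
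$$\Theta(\varphi):=\sup_{\rho\ge0}\,(\rho\varphi-\kappa\rho^{5/3})=\frac25\Big(\frac3{5\kappa}\Big)^{3/2}\varphi_+^{5/2}.$$

\subsection{The Laplace transform along a flow}
A \emph{flow with bound $\Lambda$} is a $C^2$ map $\gamma:[0,M]\times[t_0,t_1]\to\R$, where $[t_0,t_1]\subset[0,1]$, such that $M$, $t_1-t_0$ and $\partial_\alpha\gamma$ are at least $1/\Lambda$, and all first and second derivatives are bounded by $\Lambda$. Its density is $\rho=1/\partial_\alpha\gamma$ and its velocity is $v=\partial_t\gamma$. With $y=\gamma(\alpha,t)$, its action is
$$\cS(\gamma)=\iint(v^2+\kappa\rho^{2/3})\,d\alpha\,dt=\iint(\rho v^2+\kappa\rho^{5/3})\,dy\,dt.$$
We write $L^\infty=\cL$.

\begin{proposition}\label{p:flow}
For all $\Lambda,\eps>0$ there is $T_0$ such that, for $T\ge T_0$, $\ell\in[T_0,\infty]$ and every flow with bound $\Lambda$,
$$\log\E\exp\Big(-T\int_0^ML^\ell\big(T\gamma(\alpha,t_0),Tt_0;T\gamma(\alpha,t_1),Tt_1\big)\,d\alpha\Big)\le T^2\big(\cS(\gamma)+\eps M\big).$$
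\end{proposition}

\begin{proof}
The case $\ell=\infty$ follows from the others by Fatou's lemma. It is enough to obtain an error $O(\eps)M$, with a constant depending on $\Lambda$. Let $q=1+1/\eps$ and let $p=1+\eps$ be its conjugate exponent. We choose $\tau$, $D_0$ and $W$ in this order, and then let $T,\ell\to\infty$. First take $\tau\ge1$ such that $\zeta(s)\le(\kappa+\eps)s$ for all $s\ge\tau/\Lambda$.

Cut $[Tt_0,Tt_1]$ into equal slabs of thickness $\tau+o(1)$. By superadditivity and independence, we may treat the slabs separately. Fix one. For $A\in[0,TM]$, let $Y(A)$ be the value of $L^\ell$ across the slab between the two points of the curve $t\mapsto T\gamma(A/T,t/T)$. We must bound $\E\exp(-\int Y\,dA)$.

Divide $[0,TM]$ into blocks of length $W$, separated by gaps of length $\sqrt W$, and count an incomplete last block as a gap. Then
\begin{equation}\label{e:split}
\int Y\,dA\ge\sum_{\text{blocks}}\int(Y\vee(-D_0))\,dA-D_0|\text{gaps}|-\int|Y|\one_{\{Y<-D_0\}}\,dA.
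\end{equation}
The values of $A$ in a translate of $\Z$ give a $K$-regular family, with $K$ depending on $\Lambda$ and $\tau$. By \eqref{e:ui} and Jensen's inequality, we can choose $D_0$ such that
\begin{equation}\label{e:excess}
\log\E\exp\Big(q\int|Y|\one_{\{Y<-D_0\}}\,dA\Big)\le TM+1.
\end{equation}
Next choose $W\ge1/\eps$ so large that $D_0|\text{gaps}|\le\eps TM$ for large $T$, and that Lemma \ref{l:dec}(b) applies to the blocks, with a truncation level below $-D_0$ in the present units. This is possible because neighbouring blocks are at spatial distance at least $\sqrt W/\Lambda-3\Lambda\tau$.

Consider one block, and let $\rho,v$ be the density and velocity at its start. After a lattice translation, its segments are within $o(1)$ of the parallel segments from $(A/\rho,0)$ to $(A/\rho+v\tau,\tau)$, $0\le A\le W$. The pair $(\rho,v)$ ranges over a compact set, and the functional below is bounded and continuous. So (A1), \eqref{e:sym} and \eqref{e:rho} give, uniformly over blocks,
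$$\log\E\exp\Big(-p\int(Y\vee(-D_0))\,dA\Big)\le W\tau\big(pv^2+(\kappa+\eps)p^{5/3}\rho^{2/3}\big)+o(1).$$
The shift by $b$ in Lemma \ref{l:dec}(b) is $b\ell^{-1/3}=o(1)$ in these units. Apply H\"older's inequality to \eqref{e:split}, and then \eqref{e:excess} and Lemma \ref{l:dec}(b). We obtain
$$\log\E e^{-\int Y\,dA}\le\sum_{\text{blocks}}W\tau(v^2+\kappa\rho^{2/3})+O(\eps)\tau TM.$$
The total over the slabs is at most $T^2(\cS(\gamma)+O(\eps)M)$, since $v^2+\kappa\rho^{2/3}$ is nonnegative and Lipschitz.
\end{proof}

\subsection{A change of measure for line-to-point times}
The constant $\kappa$ describes an average over vertical segments only. We now show that, for the same price, one can slow down every segment at once, whatever its slope.

\begin{proposition}\label{p:seed}
For all $\varphi,\eps>0$ and all sufficiently large $\tau$, there are arbitrarily large $W$ with
$$\P\big(\cL(x,0;y,\tau)\le-\varphi\tau\text{ for all }x\in\R,\ y\in[0,W]\big)\ge e^{-(\Theta(\varphi)+\eps)\tau W}.$$
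\end{proposition}

\begin{proof}
Put $\varphi_0=5\kappa/3$, so that $\Theta(\varphi_0)=\varphi_0-\kappa$, and put $K=\sqrt{\varphi_0}+1$. Given a small $\eps$, we choose a small $\delta\le\eps$, then a small $m$, then any sufficiently large $T$, and finally a large $R$. We shall prove that
\begin{equation}\label{e:seed}
\P\big(\cL_T(x,\delta;y,1-\delta)\le-\varphi_0+3\eps\text{ for all }x\in\R,\ y\in[0,R]\big)\ge e^{-(\Theta(\varphi_0)+C\eps)T^2R}.
\end{equation}
This suffices. The scaling in \eqref{e:sym} multiplies the slowdown by $q^{-2}$ and the cost per unit area by $q^{-5}$, which matches the homogeneity of $\Theta$.

\medskip\noindent\textbf{The tilted measure.}
Let $B=\int_0^R\cL_T(x,0;x,1)\,dx$. By \eqref{e:kappa}, there are arbitrarily large $R$ for which
\begin{equation}\label{e:Z}
Z:=\E e^{-T^2B}\ge e^{(\kappa-m^2)T^2R}.
\end{equation}
Define $\Q$ by $d\Q/d\P=Z^{-1}e^{-T^2B}$. By \eqref{e:rho} with $\rho=1+m$, for large $T$,
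$$\E_\Q e^{-mT^2B}\le e^{(\varphi_0m+Cm^2)T^2R}.$$
Hence, for small $m$ and large $T$,
\begin{equation}\label{e:B}
\Q\big(B<-(\varphi_0+\eps)R\big)\le1/4.
\end{equation}

\medskip\noindent\textbf{Slanted segments under $\Q$.}
Fix a smooth function $0\le\psi\le2$, supported in $(0,\delta)$, with integral $\delta$. Let $I_i=[i\delta,(i+1)\delta]$. A \emph{strip} is a pair $P=(i,k)$ with $I_i,I_k\subset[0,R]$ and $|k-i|\delta\le K+1$. Put
$$v_P=(k-i)\delta,\qquad\psi_P(y,t)=\psi(y-i\delta-v_Pt),\qquad B_P=\frac1\delta\int\psi(x)\cL_T(i\delta+x,0;k\delta+x,1)\,dx.$$
There are at most $C_\delta R$ strips, and $\sum_P\psi_P\le C_\delta$. Given a set $S$ of strips, let
$$\rho=1-m\sum_{P\in S}\psi_P,\qquad M=R-m\delta|S|,$$
and define $\gamma(\alpha,t)$, for $\alpha\in[0,M]$, by $\int_0^{\gamma(\alpha,t)}\rho(y,t)\,dy=\alpha$. For small $m$ we have $\rho\ge1/2$, and $\gamma$ is a flow with a bound depending only on $\delta$. Its density is $\rho$, and $\rho v=-m\sum_Sv_P\psi_P$. Expanding in $m$,
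$$\cS(\gamma)\le\kappa R-\varphi_0m\delta|S|+C_\delta m^2R.$$

The flow, together with mass $m\psi$ carried along each strip of $S$, is a coupling of Lebesgue measure on $[0,R]$ with itself. For a continuous function satisfying \eqref{e:quad}, the monotone coupling maximizes the integral among all couplings \cite{Tch}. Here the monotone coupling is the identity, so
$$B\ge\int_0^M\cL_T(\gamma(\alpha,0),0;\gamma(\alpha,1),1)\,d\alpha+m\delta\sum_{P\in S}B_P.$$
Proposition \ref{p:flow}, with $\ell=\infty$ and error $m^2$, and \eqref{e:Z} now give
$$\E_\Q\exp\Big(T^2m\delta\sum_{P\in S}(B_P+\varphi_0)\Big)\le e^{C_\delta m^2T^2R}.$$
This holds for all $T$ beyond a threshold that does not depend on $R$ or $S$.

Call $P$ \emph{bad} if $B_P>-\varphi_0+\eps$. If $|S|\ge\eps R$ and $m$ is small, the $\Q$-probability that all strips of $S$ are bad is at most $e^{-m\delta\eps^2T^2R/2}$. There are at most $2^{C_\delta R}$ sets $S$. So for large $T$, the event $\mathcal G$ that fewer than $\eps R$ strips are bad has $\Q(\mathcal G)\ge3/4$. We undo the tilt using \eqref{e:Z} and \eqref{e:B}:
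\begin{equation}\label{e:G}
\P(\mathcal G)=Z\,\E_\Q\big[e^{T^2B}\one_{\mathcal G}\big]\ge\tfrac12e^{(\kappa-m^2-\varphi_0-\eps)T^2R}\ge e^{-(\Theta(\varphi_0)+2\eps)T^2R}.
\end{equation}

\medskip\noindent\textbf{From averages to all endpoints.}
A \emph{window} is an interval $[l,l+1]$ with $l\in\Z\cap[0,R]$. Call it \emph{rough} if
$$\cL_T(x,0;x',\delta)<-\eps\quad\text{or}\quad\cL_T(x,1-\delta;x',1)<-\eps$$
for some $x,x'$ within $K+3$ of $l$ with $|x-x'|\le\delta$. If there are $\eps R$ rough windows, then at least $c\eps R$ of them are rough in the same thin slab and at mutual distance at least $2K+8$. Lemma \ref{l:dec}(b) for $\cL$ applies to these, because its truncation level is $-c/\delta<-\eps$ in the present units. We use it with continuous functionals lying between the indicators of roughness at levels $\eps$ and $\eps/2$. By Lemma \ref{l:crude}(a), the probability of $\eps R$ rough windows is at most
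$$2^{R+2}\big(C\delta^{-1}e^{-cT^2\eps^3/\delta}\big)^{c\eps R}.$$
If $\delta$ is small and $T$ is large, this is less than half the right side of \eqref{e:G}.

Call a window \emph{exceptional} if it is rough, or within $K+3$ of $0$ or $R$, or meets $I_k$ for some bad strip $(i,k)$. Suppose that $y$ lies in a window that is not exceptional, and that $|x-y|\le K$. Choose $i,k$ with $x\in I_i$ and $y\in I_k$. For all $x'\in I_i$ and $y'\in I_k$, superadditivity gives $\cL_T(x,\delta;y,1-\delta)\le\cL_T(x',0;y',1)+2\eps$. Averaging over the strip $(i,k)$,
\begin{equation}\label{e:flat}
\cL_T(x,\delta;y,1-\delta)\le-\varphi_0+3\eps.
\end{equation}
On $\mathcal G$, if fewer than $\eps R$ windows are rough and $R$ is large, at most $5\eps R$ windows are exceptional. By the pigeonhole principle there is a deterministic set $\mathcal E$ of at most $5\eps R$ windows with the following property. With probability at least $2^{-R-2}e^{-(\Theta(\varphi_0)+2\eps)T^2R}$, \eqref{e:flat} holds whenever $|x-y|\le K$ and $y$ lies in a window outside $\mathcal E$.

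This event is decreasing, and we intersect it with two more kinds of decreasing events. For each window in $\mathcal E$, we require \eqref{e:flat} for all $x\in\R$ and all $y$ in the window. By Lemma \ref{l:crude}(b), this has probability at least $e^{-CT^2}$, with $C$ independent of $\delta$ and $\eps$. For each other window, we require \eqref{e:flat} for $|x-y|>K$. By \eqref{e:shape} and translation invariance, this has probability at least $1/2$ for large $T$. Harris' inequality gives \eqref{e:seed}.
\end{proof}

\subsection{Stacking the slabs}
We return to the lattice. For a $C^1$ function $u(y,t)$, write $\varphi_u=\frac14u_y^2-u_t$. Let $\mathcal B=[-H,H]\times[0,t_1]$, and let $L^\ell_{T\mathcal B}$ be defined like $L^\ell$, using only paths whose rescaled position stays in $[-HT,HT]$.

\begin{proposition}\label{p:stack}
Let $u\in C^1(\mathcal B)$ and $\eps>0$. For all sufficiently large $T$ and $\ell$, the decreasing event
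$$\Big\{L^\ell_{T\mathcal B}(Tx,0;Ty,Tt_1)\le T\big(u(y,t_1)-u(x,0)+\eps\big)\text{ for all }x,y\in[-H,H]\Big\}$$
has probability at least $\exp\big(-T^2(\iint_{\mathcal B}\Theta(\varphi_u)+\eps)\big)$.
\end{proposition}

\begin{proof}
Again it is enough to obtain errors $O(\eps)$, with constants depending on $u$ and $\mathcal B$. Let $\Lambda$ bound $|u_y|$ and $|u_t|$, and put $U(y,t)=Tu(y/T,t/T)$. Consider the finitely many positive multiples $\varphi$ of $\eps$ up to $\max(\varphi_u)_++\eps$. Choose one $\tau\geq1$ that works in Proposition \ref{p:seed} for all of them, and corresponding widths $W(\varphi)\ge1/\eps$.

Cut $[0,Tt_1]$ into equal slabs of thickness $\tau+o(1)$. In each slab $[s,s']$, cover $[-HT,HT]$ by consecutive windows, from left to right, as follows. At the left end $y_0$ of the next window, let $p=u_y(y_0/T,s/T)$, and let $\varphi$ be the least positive multiple of $\eps$ exceeding $\varphi_u(y_0/T,s/T)$. The window is $J=[y_0,y_0+W(\varphi)]$. For a constant $K'$, require for all $y\in J$ that
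\begin{align}
L^\ell(x,s;y,s')&\le p(y-x)+(p^2/4-\varphi+\eps)\tau&&\text{if }|x-y|\le K',\label{e:near}\\
L^\ell(x,s;y,s')&\le-\Lambda(|x-y|+2\tau)&&\text{if }|x-y|>K'.\label{e:far}
\end{align}
By Lemma \ref{l:max}, we can fix $K'$, independently of $T$ and $\ell$, such that \eqref{e:far} has probability at least $1/2$.

The shear in \eqref{e:sym}, with $v=-p/2$, turns the event of Proposition \ref{p:seed} into the event that $\cL(x,0;y,\tau)\le p(y-x)+(p^2/4-\varphi)\tau$ for all $x$ and for all $y$ in an interval of length $W(\varphi)$. Condition \eqref{e:near} leaves a margin $\eps\tau$ and involves only a compact set of endpoints. By (A1), for large $T$ and $\ell$, and uniformly in $|p|\le\Lambda$, it has probability at least $\frac12e^{-(\Theta(\varphi)+\eps)\tau W(\varphi)}$.

By Harris' inequality, all these requirements hold together with probability at least
$$\prod_{\text{windows}}\tfrac14e^{-(\Theta(\varphi)+\eps)\tau W(\varphi)}\ge\exp\Big(-T^2\Big(\iint_{\mathcal B}\Theta(\varphi_u)+O(\eps)\Big)\Big).$$
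Suppose they do. Since $u_t=u_y^2/4-\varphi_u$ and $\nabla u$ is uniformly continuous, for large $T$ we have
$$L^\ell(x,s;y,s')\le U(y,s')-U(x,s)+2\eps\tau$$
in every slab and for all $x,y\in[-HT,HT]$. Along any sequence of crossing points of the slabs, these bounds telescope. Given one crossing point, there are $O(\tau\ell)$ choices for the next. So summing over the sequences adds at most $\beta^{-1}\ell^{-1/3}\log(C\tau\ell)\le\eps\tau$ per slab, for large $\ell$.
\end{proof}

\subsection{The optimal profile and the end of the proof}\label{s:lens}
It remains to find a function $u$ and a flow for which Propositions \ref{p:flow} and \ref{p:stack} give the same answer. Parametrize $t\in[0,1]$ by $s\in[0,\pi]$ through $dt=\frac34\sin^3s\,ds$, and put
$$w(t)=\frac{\sqrt2}4\sin^3s,\qquad\Phi(t)=\frac2{3\sin^2s}.$$
Then $w'=\sqrt2\cot s$, $w''=-\Phi/w$ and $\int_0^1\Phi\,dt=1$. The product $\Phi^{3/2}w$ is constant, and $w\asymp t^{3/4}$ near $t=0$. For $0<t<1$, define
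$$u(y,t)=-\int_0^t\Phi-w'(t)\cdot\begin{cases}y^2/w(t),&|y|\le w(t),\\2|y|-w(t),&|y|\ge w(t).\end{cases}$$
This function is $C^1$, and direct differentiation gives
$$\varphi_u=\Phi\,(1-y^2/w^2)\ \text{ for }|y|\le w,\qquad\varphi_u=2\Phi\,(1-|y|/w)\le0\ \text{ for }|y|\ge w.$$
Let $\cI=\iint_{\R\times(0,1)}\Theta(\varphi_u)$. It is finite, since $\Phi^{5/2}w$ is a constant multiple of $\Phi$. By symmetry, half of it comes from $t\le1/2$.

We treat the two geometries together. Let $t_*=1$ and $Y=L^\ell(0,0;0,T)$ in the point-to-point case. Let $t_*=1/2$ and $Y=\max_yL^\ell(0,0;y,T/2)$ in the point-to-line case. Note that $u(y,1/2)=-1/2$ for all $y$. We claim that
\begin{equation}\label{e:claim}
\lim_{T,\ell\to\infty}T^{-2}\log\P(Y\le-t_*T)=-t_*\cI .
\end{equation}

\medskip\noindent\textbf{Upper bound.}
Let $\rho=(3\varphi_u/5\kappa)^{3/2}$ on $|y|\leq w$, so that $\rho\varphi_u-\kappa\rho^{5/3}=\Theta(\varphi_u)$. Since $\Phi^{3/2}w$ is constant, $\rho$ is transported by the curves $y=zw(t)$. Keep only the curves with $|z|\le z_0<1$. Let $M$ be their total mass, label them by mass $\alpha\in[0,M]$, and call the resulting family $\gamma$. Its velocity is $v=-u_y/2$, so $\frac d{dt}u=-v^2-\varphi_u$ along each curve. Between times $0$ and $t_*$, $u$ decreases from $0$ to $-t_*$ along each curve. Hence
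\begin{equation}\label{e:action}
\iint(\rho v^2+\kappa\rho^{5/3})=t_*M-\iint\Theta(\varphi_u),
\end{equation}
where both integrals are over $\{|y|\le z_0w(t),\ t\le t_*\}$.

Cut the curves at time $\delta$ and, if $t_*=1$, also at time $1-\delta$. By superadditivity, $MY$ is at least the sum of the $\alpha$-integrals of $L^\ell$ over the two or three pieces, and these are independent. On the main piece $\gamma$ is a flow, and Proposition \ref{p:flow} applies. An end piece lasts for time $\delta T$ and has displacement $O(\delta^{3/4}T)$. In rescaled units, \eqref{e:lap} and Jensen's inequality bound its contribution to $\log\E e^{-TMY}$ by
$$CMT\big(\sqrt{M\delta}\,T+\sqrt\delta\,T+T^{1/3}\big).$$
Let $T,\ell\to\infty$ and then $\delta\to0$. We find that $\limsup T^{-2}\log\E e^{-TMY}$ is at most \eqref{e:action}. Markov's inequality, followed by $z_0\to1$, gives the upper bound in \eqref{e:claim}.

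\medskip\noindent\textbf{Lower bound.}
Fix a small $\eps>0$. Let $t_2=1-\delta$ if $t_*=1$, and $t_2=1/2$ otherwise. Choose $\delta\le\eps$ and then $\delta'\in(0,1)$ so small that $u(x,\delta)\ge-\eps$ for $|x|\le\delta'$, and $u(0,t_2)\le-t_*+\eps$. Apply Proposition \ref{p:stack} to $u(\cdot,\delta+\cdot)$ on $[-H,H]\times[0,t_2-\delta]$. Whatever $H$ is, the integral there is at most $t_*\cI$.

Now apply Lemma \ref{l:dec}(a) to the whole system, with $J$ corresponding to $[-\delta'T,\delta'T]$ and $r\asymp HT^{1/3}$. With probability at least $1/2$, the paths from $J$ to any given endpoint that leave the box have rescaled free energy at most $-cH^2T$. Fix $H$ with $cH^2\ge1$. By Harris' inequality, with probability at least $\frac12e^{-(t_*\cI+\eps)T^2}$,
\begin{equation}\label{e:window}
L^\ell\big(x,0;y,(t_2-\delta)T\big)\le-(t_*-4\eps)T\qquad\text{for all }|x|\le\delta'T.
\end{equation}
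Here $y=0$ in the point-to-point case, and \eqref{e:window} holds for all $y$ simultaneously in the point-to-line case.

Given $n$ and $a$, choose $T$ and $\ell$ so that $(t_2-\delta)T\ell=n$ and $(t_*-4\eps)T\ell^{1/3}=an^{1/3}$. Then $T^2=(1+O(\eps))a^3/t_*^2$, and $\ell\asymp n/a^{3/2}$. In lattice units, \eqref{e:window} says that the free energy is at most $-an^{1/3}$ from every starting point with $|x|\le c\delta'\sqrt a\,n^{2/3}$. As $\eps$ is arbitrary, this gives the lower bound in \eqref{e:claim}. It also gives that bound uniformly over starting points $|x|\le n^{2/3}$, once $a$ is large.

\medskip\noindent\textbf{The value of the constant.}
In lattice units, \eqref{e:claim} is Theorem \ref{t:tail} with $\cI$ in place of $1/12$ and $2\cI$ in place of $1/6$. Fix $\eps>0$ and $a\ge a_0$, and let $n\to\infty$ in the point-to-point estimate. By (A1),
$$e^{-(\cI+\eps)a^3}\le F_2(-a)\le e^{-(\cI-\eps)a^3}.$$
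Letting $a\to\infty$ and then $\eps\to0$ gives $\cI=1/12$. This completes the proof of Theorem \ref{t:tail}.\qed

\medskip
The constant in the tail of $F_1$ was never used. The value $1/6$ that we obtain agrees with $\log F_1(-2^{2/3}a)\sim-a^3/6$, which is an independent check on the computation.

\end{document}
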